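\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Mod}{Mod}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Br}{\mathcal{B}}
\newcommand{\cj}[2]{{}^{#1}#2}

\title[The Hopf property for projective groups]{The Hopf property for fundamental groups of smooth projective varieties --- A strengthening of a theorem of Toledo}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F35; 32J27; 20F36; 20E26}
\keywords{fundamental group; K\"ahler groups; Hopfian groups; orbifolds}

\begin{document}

\begin{abstract}
We construct a smooth complex projective surface whose fundamental group is isomorphic to a proper quotient of itself. Thus K\"ahler groups need not be Hopfian. This strengthens Toledo's theorem that they need not be residually finite.
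\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A group is \emph{Hopfian} if all its surjective endomorphisms are injective. By a theorem of Malcev \cite{Mal}, finitely generated residually finite groups are Hopfian, and so are finitely generated linear groups. This covers the classical examples of \emph{projective groups}, that is, of fundamental groups of smooth complex projective varieties.

Serre asked whether every projective group is residually finite. The answer was given by Toledo.

\begin{thm}\cite{Tol}\label{thm:Toledo}
There is a smooth complex projective variety whose fundamental group is not residually finite.
\end{thm}

Other examples are due to Catanese--Koll\'ar and Nori, see \cite{CK}, and Hu and Wu \cite{HW} have recently found infinite projective groups with no nontrivial finite quotient. These constructions rest on theorems of Deligne and Raghunathan on central extensions of arithmetic groups. They do not provide endomorphisms, and they leave open whether every projective group has the weaker property of being Hopfian. Kulikova \cite{Kul} obtained non-Hopfian groups from complements of pseudo-holomorphic curves in $\mathbb{P}^2$ and of algebraic curves in a bidisc. As far as we know, no example was available among K\"ahler groups, or even among fundamental groups of smooth quasi-projective varieties.

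Here we construct one, starting from a ring in which a one-sided inverse is not two-sided. Throughout, $k=\mathbb{F}_3$ and
$$N(x):=1+x+x^2+x^3 .$$
Let $X$ be a normal projective surface whose singular points are all of type $A_3$, and let $G=\pi_1(X_\reg)$. For each singular point $p$ choose a sign $\varepsilon_p=\pm1$, and let $\nu_p\in G$ be the image of a generator of the local fundamental group $\mathbb{Z}/4$. Put
$$R=R(X,\varepsilon):=k[G]\big/\big(N(\varepsilon_p\nu_p)\ :\ p \text{ singular}\big),$$
the quotient by a two-sided ideal. The map $g\mapsto g^{-1}$ induces an involution $*$ of $R$. We write $R^\pm=\{r\mid r^*=\pm r\}$.

A \emph{skew-Hermitian form} on a left $R$-module $M$ is a biadditive map to $R$ such that $\langle rv,sw\rangle=r\langle v,w\rangle s^*$ and $\langle w,v\rangle=-\langle v,w\rangle^*$. Its \emph{Heisenberg group} is $H(M):=M\times (R^+/k)$, with the law
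$$(v,r)(w,s)=\big(v+w,\ r+s+\tfrac12(\langle w,v\rangle-\langle v,w\rangle)\big).$$
With this notation, the first main Theorem reads as follows.

\begin{thm}\label{thm:First}
Let $X,\varepsilon$ and $R$ be as above, with $R\neq0$. There is a smooth projective surface whose fundamental group is a semidirect product
$$H(M)\rtimes C .$$
Here $M$ is an $R$-module with a skew-Hermitian form taking the value $1$, and $C$ acts on $M$ by $R$-linear isometries and trivially on $R^+/k$.
\end{thm}

Scalars commute with the action of $C$, and this gives the following criterion.

\begin{cor}\label{cor:Criterion}
If some $y\in R$ satisfies $yy^*=1\neq y^*y$, then the group of Theorem \ref{thm:First} is not Hopfian.
\end{cor}

We find such an element when $X$ is a suitable cyclic cover of a ball quotient. This yields the second main Theorem, which implies Theorem \ref{thm:Toledo}.

\begin{thm}\label{thm:Second}
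There is a smooth complex projective surface whose fundamental group is not Hopfian. Moreover, the center of this group contains an infinite elementary abelian $3$-group.
\end{thm}

The group in Theorem \ref{thm:First} is the orbifold fundamental group of a space of configurations of eight points on the curves of a pencil on $X$. Its subgroup $H(M)$ comes from moving the eight points around a base point of the pencil.

Several ingredients have predecessors. Projective groups were obtained by killing powers of Dehn twists by Bogomolov--Katzarkov \cite{BK} and Eyssidieux--Funar \cite{EF}. The representation which prescribes our orbifold structure is a variant of the Long--Moody construction \cite{Lon}. Rescaling a unipotent subgroup to violate the Hopf property goes back to Abels \cite{Abe}, and the link between this property and one-sided inverses in group algebras appears, for wreath products, in the work of Bradford and Fournier-Facio \cite{BF}. The labellings of trees in \S\ref{ss:Module} are modelled on Piantadosi's subshifts without periodic points \cite{Pia}.

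Section \ref{sec:Prelim} collects facts on orbifolds, twisted homology and pencils. Theorem \ref{thm:First} is proved in Section \ref{sec:Main}. Corollary \ref{cor:Criterion} and Theorem \ref{thm:Second} are deduced from it in Section \ref{sec:Appl}.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Projective quotients of quasi-projective groups}
Let $W$ be a smooth connected quasi-projective variety, and let $\Delta^*\subset\Delta$ be the punctured disc. Consider the holomorphic maps $\Delta^*\to W$ which extend to a holomorphic map from $\Delta$ to a projective compactification of $W$. An element of $\pi_1(W)$ is an \emph{algebraic loop} if it is freely homotopic to the image of a small circle under such a map. If $W'\to W$ is a finite \'etale cover, an element of $\pi_1(W')$ is algebraic if and only if its image in $\pi_1(W)$ is.

\begin{prop}\label{prop:Projective}
Let $\rho$ be a homomorphism from $\pi_1(W)$ to a group, under which every algebraic loop has finite order. Let $\Gamma$ be the quotient of $\pi_1(W)$ by the normal subgroup generated by the algebraic loops in $\ker\rho$. Then $\Gamma$ is the fundamental group of a smooth projective surface.
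\end{prop}

\begin{proof}
Take a smooth projective compactification with simple normal crossing boundary $\bigcup D_i$. Let $\mu_i$ be a meridian of $D_i$ and let $m_i$ be the order of $\rho(\mu_i)$. An algebraic loop is conjugate to a product of powers of the commuting meridians at some point. Hence the algebraic loops fall into finitely many conjugacy classes modulo the $\mu_i^{m_i}$. It follows that $\Gamma$ is obtained by killing finitely many algebraic loops of $\ker\rho$.

If the disc defining one of them passes through $D_i\cap D_j$, blow up this intersection. This lowers the total order of contact of the disc with the boundary. After finitely many steps each of our loops is conjugate to a power of a single meridian. For the new compactification we therefore have
$$\Gamma=\pi_1(W)/\langle\!\langle \mu_i^{m_i}\rangle\!\rangle .$$
This is the fundamental group of the orbifold (root stack) $\mathcal W$ with order $m_i$ along $D_i$.

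Such groups are projective by \cite[Lemma 6]{HW}, which extends a construction of Godeaux--Serre type. We recall the argument. On $\mathcal W$ consider the bundle $\mathcal E=(\mathcal O\oplus\bigoplus_i\mathcal O(D_i/m_i))^{\oplus3}$. The eigenspaces of a nontrivial isotropy element on $\mathcal E$ have codimension at least $3$. So the locus $P^\circ\subset\mathbb P(\mathcal E)$ of trivial isotropy is a smooth variety whose complement has codimension at least $3$, and $\pi_1(P^\circ)=\pi_1(\mathbb P(\mathcal E))=\Gamma$. The coarse space of $\mathbb P(\mathcal E)$ is projective. A general two-dimensional linear section of it lies in $P^\circ$, is smooth, and has fundamental group $\Gamma$ by the quasi-projective Lefschetz theorem \cite[Theorem 1.1.3]{HL}.
\end{proof}

\subsection{Punctured surfaces}\label{ss:Surfaces}
Let $F$ be a closed oriented surface of genus at least $2$, let $x_0\in F$, and let $P\subset F\setminus\{x_0\}$ consist of eight points. Put
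$$\pi=\pi_1(F,x_0),\qquad \Pi=\pi_1(F\setminus P,x_0),\qquad K=\ker(\Pi\to\pi).$$
The mapping class group $\Mod=\Mod(F,P,x_0)$ acts on $\Pi$. We denote by $T_c$ the Dehn twist about a curve $c$.

We use the Birman exact sequences, see \cite[Sections 4.2 and 9.1]{FM}. The braid group $\Br$ of $P$ in $F\setminus\{x_0\}$ is the kernel of $\Mod\to\Mod(F,x_0)$. Pushing $x_0$ embeds $\Pi$ as a normal subgroup of $\Mod$, which acts on $\Pi$ by inner automorphisms. Under this embedding $K\subset\Br$, and a simple loop at $x_0$ becomes $T_{c'}T_{c''}^{-1}$, where $c',c''$ bound an annular neighborhood of the loop.

\subsubsection{Twisted homology}
Let $\Lambda\ne0$ be a $k$-algebra with an involution. Let $\theta:\Pi\to\Lambda^\times$ be a homomorphism such that $\theta(g)^*=\theta(g)^{-1}$, and equal to $-1$ on the meridians of $P$. The left $\Lambda$-module $L_\theta=H_1(F\setminus P,x_0;\theta)$ has generators $[g]$, for $g\in\Pi$, and relations $[gh]=[g]+\theta(g)[h]$. In particular
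\begin{equation}\label{eq:Conj}
[ghg^{-1}]=\theta(g)[h]+\big(1-\theta(ghg^{-1})\big)[g].
\end{equation}
The boundary map $\partial:L_\theta\to\Lambda$ is given by $\partial[g]=\theta(g)-1$. It is surjective, as one sees on a meridian. Its kernel $M_\theta=H_1(F\setminus P;\theta)$ carries the twisted intersection form, which is skew-Hermitian.

Let $\Sigma$ be obtained from $F\setminus P$ by replacing $x_0$ with a boundary circle $\delta$. Define $\hat L_\theta$ and $\partial$ in the same way from $\pi_1(\Sigma)$, with base point on $\delta$. As $\delta$ belongs to a basis of the free group $\pi_1(\Sigma)$, the class $[\delta]$ belongs to a basis of $\hat L_\theta$, and $\hat L_\theta/\Lambda[\delta]=L_\theta$.

Let $Q$ be the group of $\Lambda$-linear automorphisms of $\hat L_\theta$ which preserve $\partial$ and $[\delta]$. The twist $T_\delta$ acts as $z^{\pm1}$, where $z(m)=m+\partial(m)[\delta]$. The element $z$ is central in $Q$ and has order $3$. So we obtain a homomorphism
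\begin{equation}\label{eq:Rep}
\{\text{elements of $\Mod$ preserving }\theta\}\longrightarrow Q/\langle z\rangle .
\end{equation}

\subsubsection{Action of twists and pushes}
\begin{lem}\label{lem:Twist}
Let $c_1,\ldots,c_r$ be disjoint simple closed curves in $\Sigma$, joined to the base point by paths. Suppose that $\tau_i=\theta(c_i)$ satisfies $\tau_i^d=1$ for all $i$, and let $h$ be a product of powers of the $T_{c_i}^d$. Then $h$ preserves $\theta$, and $(h-1)^2=0$ on $\hat L_\theta$. If moreover $1+\tau_i+\cdots+\tau_i^{d-1}=0$ for all $i$, then $h$ acts trivially.
\end{lem}

\begin{proof}
For every loop $g$ we have $h(g)=wg$, where $w$ is a product of conjugates of the $c_i^{\pm d}$. Thus $\theta(w)=1$, and $[h(g)]-[g]=[w]$ is a linear combination of the classes
$$[c_i^d]=(1+\tau_i+\cdots+\tau_i^{d-1})[c_i].$$
On the based loop $c_i$, the map $h$ only changes the path to the base point. So $h(c_i)=w_ic_iw_i^{-1}$ with $\theta(w_i)=1$, and $h$ fixes $[c_i^d]$ by \eqref{eq:Conj}.
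\end{proof}

\begin{lem}\label{lem:Push}
Let $g\in\Pi$ with $\theta(g)=\pm1$. The push along $g$ acts on $L_\theta$ by $m\mapsto\theta(g)m-\partial(m)[g]$. If $\theta(g)=1$, its lifts to $\Sigma$ act on $\ker\partial\subset\hat L_\theta$ by $m\mapsto m-\langle m,[g]\rangle[\delta]$.
\end{lem}

\begin{proof}
The first formula is \eqref{eq:Conj}. When the boundary circle is dragged along $g$, a cycle $m$ acquires a copy of $\delta$ at each of its crossings with $g$, weighted by the sign of the crossing and by the monodromy. The sum of these weights is the twisted intersection number. We fix the global sign of the form so that the formula holds.
\end{proof}

\subsection{Pencils}\label{ss:Pencils}
Let $X,\varepsilon,G$ and $R$ be as in the Introduction. Take a general pencil of hypersurface sections of large degree, and blow up its base points. We obtain a fibration $\hat X\to\mathbb P^1$, with a section given by an exceptional curve. Let $B\subsetneq\mathbb P^1$ be the set over which the fibers are smooth. Let $F$ be a smooth fiber and let $x_0$ be its point on the section.

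Each singular fiber has one node, where the fibration has the local form $uv=t^{d_j}$. Here $d_j=1$ at a smooth point of $X$, and $d_j=4$ at a singular point $p$, in which case we put $\varepsilon_j=\varepsilon_p$. Choose a standard system of loops in $B$ around the singular values, with vanishing cycles $c_j\subset F\setminus\{x_0\}$. The monodromy of the $j$-th loop is $T_{c_j}^{d_j}$.

If $d_j=4$, the cycle $c_j$ generates the local fundamental group at $p$. As there is a section, van Kampen's theorem gives $G=\pi/\langle\!\langle c_j^{d_j}\rangle\!\rangle$, and the monodromy preserves the map $\pi\to G$. Since $(x-1)N(x)=x^4-1$, we get
\begin{equation}\label{eq:Ideal}
R=k[\pi]/I,\qquad I=\big(c_j-1\ \text{ for } d_j=1,\quad N(\varepsilon_jc_j)\ \text{ for } d_j=4\big).
\end{equation}

\section{A projective group with a normal Heisenberg subgroup}\label{sec:Main}
We keep the notation of \S\ref{ss:Surfaces} and \S\ref{ss:Pencils}, and we assume that $R\ne0$.

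\subsection{Constructing the group}

\subsubsection{The space of configurations}
Let $Y\to B$ be the variety of unordered sets of eight distinct points of a fiber, none of them on the section. Take $P\subset F$ as base point. Since $\pi_2(B)=0$, there is an exact sequence
$$1\to\Br\to\pi_1(Y)\to\pi_1(B)\to1,$$
and the monodromy $\pi_1(Y)\to\Mod$ extends the inclusion of $\Br$. It follows that $K\subset\Br$ is normal in $\pi_1(Y)$, and that conjugation on $K$ agrees with the action of $\Mod$ on $\Pi$.

Fix a character $\chi:\Pi\to\{\pm1\}$ equal to $-1$ on the meridians of $P$. It exists because $|P|$ is even. Let $W\to Y$ be the finite \'etale cover such that $\pi_1(W)$ is the stabilizer of $\chi$, and put
$$\Br_\chi=\Br\cap\pi_1(W)\supset K,\qquad K^+=K\cap\ker\chi .$$
We call the elements of $K^+$ \emph{even} and the other elements of $K$ \emph{odd}.

Let $\theta_0:\Pi\to k[\pi]^\times$ be the product of $\chi$ with the projection to $\pi$, and let $\theta:\Pi\to R^\times$ be its reduction modulo $I$. Write $M_0=M_{\theta_0}$ and $M=M_\theta$. As $\partial$ is a split surjection, $M=M_0/IM_0$. The group $\Br_\chi$ preserves $\theta_0$, so it acts $k[\pi]$-linearly on $L_{\theta_0}$ and $M_0$. The group $\pi_1(W)$ preserves $\theta$, so \eqref{eq:Rep} with $\Lambda=R$ gives
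$$\rho:\pi_1(W)\to Q/\langle z\rangle .$$

\begin{lem}\label{lem:Finite}
Every algebraic loop of $W$ has finite order under $\rho$.
\end{lem}

\begin{proof}
The loop comes from a family of curves over $\Delta^*$, with nine marked points, which maps to $\hat X$. After a base change, this family has a semistable model over $\Delta$ which maps to $\hat X$, and in which the marked points form disjoint sections through smooth points of the fibers. So the monodromy $h$ of a power of our loop is a product of twists about disjoint vanishing cycles.

Each of these cycles can be moved in $X_\reg$ into an arbitrarily small neighborhood of a point of $X$. Its image in $G$, and hence its image under $\theta$, has order dividing $4$. By Lemma \ref{lem:Twist} we have $(h^4-1)^2=0$. As the characteristic is $3$, the element $h^{12}$ acts trivially.
\end{proof}

\begin{defn}
Let $\Gamma$ be the quotient of $\pi_1(W)$ by the normal subgroup generated by the algebraic loops in $\ker\rho$. Let $E\lhd\Gamma$ be the image of $K^+$.
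\end{defn}

By Proposition \ref{prop:Projective}, $\Gamma$ is the fundamental group of a smooth projective surface. The homomorphism $\rho$ factors through $\Gamma$. We will show that it identifies $E$ with $H(M)$.

\subsubsection{Some relations in $\Gamma$}
An \emph{$r$-loop} is an element of $\Pi$ which is freely homotopic in $F\setminus P$ to the boundary, with either orientation, of a disc containing exactly $r$ points of $P$. It belongs to $K$.

\begin{lem}\label{lem:DiscRelations}
Let $g$ be an $r$-loop. In $\Gamma$ we have $g^2=1$ if $r$ is odd, and $g^3=1$ if $r$ is even.
\end{lem}

\begin{proof}
Inner automorphisms of $\Pi$ are induced by homeomorphisms, so $g$ is represented by a simple loop at $x_0$. Hence $g=T_{c'}T_{c''}^{-1}$, where $c',c''$ are disjoint and bound discs with the same $r$ points of $P$, and one of these discs contains $x_0$.

Each of the two twists is, up to inversion, an algebraic loop in a fiber of $Y$: in a local coordinate, centered at $x_0$ if the disc contains it, multiply the $r$ points by $t\in\Delta^*$. We have $\theta(c')=\theta(c'')=(-1)^r$. By Lemma \ref{lem:Twist}, the squares of the twists lie in $\ker\rho$ if $r$ is odd, and their cubes do if $r$ is even.
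\end{proof}

\begin{lem}\label{lem:AnnulusRelations}
Let $c',c''\subset F\setminus P$ bound an annulus in $F\setminus\{x_0\}$ which contains exactly two points of $P$, and whose core is isotopic to $c_j$ in $F\setminus\{x_0\}$. Put $\eta=\chi(c')=\chi(c'')$, and suppose that
$$(d_j,\eta,d)\in\{(1,1,3),\ (1,-1,2),\ (4,\varepsilon_j,4)\}.$$
Then the braid $(T_{c'}T_{c''}^{-1})^d$ belongs to $\Br_\chi$ and is trivial in $\Gamma$.
\end{lem}

\begin{proof}
Near the $j$-th singular fiber take eight disjoint holomorphic sections which avoid the node and the fixed section. If $c_j$ separates, distribute them among its two sides in the way that $c'$ distributes $P$. They define an algebraic loop of $Y$. Joining it to the base point by a suitable path, we obtain an element $\gamma'\in\pi_1(Y)$ over the $j$-th loop of $B$, with monodromy $T_{c'}^{d_j}$. We obtain $\gamma''$ from $c''$ in the same way.

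In the three cases $\tau=\theta(c')$ is respectively $1$, $-1$ and a conjugate of $\varepsilon_p\nu_p^{\pm1}$. So $1+\tau+\cdots+\tau^{d-1}=0$ in $R$, and likewise for $c''$. By Lemma \ref{lem:Twist}, the algebraic loops $\gamma'^{\,d/d_j}$ and $\gamma''^{\,d/d_j}$ lie in $\ker\rho\subset\pi_1(W)$. Their quotient is the braid in the statement.
\end{proof}

\subsection{The subgroup $E$ is nilpotent}
Let $\bar K$ be the quotient of $K$ by the squares of all $1$-loops and $3$-loops and the cubes of all $2$-loops. Let $\bar E\subset\bar K$ be the image of $K^+$. The group $\Mod$ acts on both. By Lemma \ref{lem:DiscRelations}, $E$ is a quotient of $\bar E$. We write $\cj{g}{x}=gxg^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$.

\subsubsection{Generators}
Choose a closed disc $\mathbb D\subset F$ with $x_0$ on its boundary and $P=\{p_1,\ldots,p_8\}$ in its interior. Choose in it standard rays from $x_0$ to the $p_i$, with meridians $a_i$. The $2$-loop $u_i=a_ia_{i+1}$ surrounds an arc $\alpha_i$ from $p_i$ to $p_{i+1}$.

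Let $\Pi_0\subset\Pi$ consist of the loops outside the interior of $\mathbb D$. Then $\Pi$ is generated by $\Pi_0$ and the $a_i$. Hence $\Pi=K\Pi_0$, and $K$ is generated by the $\cj{g}{a_i}$ with $g\in\Pi_0$.

The braid group $B_8\subset\Br_\chi$ of $\mathbb D$ fixes $\Pi_0$. Its generator $\sigma_i$ sends $a_i$ to $a_ia_{i+1}a_i^{-1}$ and $a_{i+1}$ to $a_i$, and fixes the other $a_j$. A \emph{slide} is a braid which moves only $p_8$, along a loop avoiding the first seven rays. It fixes $a_1,\ldots,a_7$.

\begin{lem}\label{lem:Moves}
\begin{enumerate}
\item The group $\Br$ is generated by $B_8$ and the slides.
\item Every $2$-loop is conjugate in $\Pi$ to $\beta(u_1)^{\pm1}$ for some $\beta\in\Br_\chi$.
\item For each $f\in\pi$ there is $\beta_f\in\Br_\chi$ which conjugates $a_1,a_2,a_3$ by a common lift of $f$ and fixes $a_4,a_5,a_6$.
\item The group $K^+$ is generated by the $2$-loops and the squares of the $1$-loops.
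\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) describes the usual generators of a surface braid group, see \cite{Bel}. Any simple arc in $F\setminus\{x_0\}$ between two points of $P$, disjoint from the other six, is the image of $\alpha_1$ under a braid. This gives (2) with $\beta\in\Br$. Dragging a small disc containing $\alpha_1\cup\alpha_2$ along a loop which avoids the last five rays gives (3) with $\beta_f\in\Br$.

Two characters of $\Pi$ equal to $-1$ on the meridians differ by a character of $\pi$. A slide multiplies such a character by the mod $2$ intersection number with its loop, and every character $\pi\to\{\pm1\}$ arises in this way. So we can bring $\beta$ and $\beta_f$ into $\Br_\chi$ by precomposing with slides.

For (4), divide $\Pi$ by the normal subgroup generated by the elements in question. All the $a_i$ become one element $a$, with $a^2=1$. The group $\Pi_0$ is generated by simple loops $g$. For each of them there is a simple arc from $p_1$ to $p_2$ which leaves $\mathbb D$ once, following $g$, and its $2$-loop gives the relation $a\cdot\cj{g}{a}=1$. Thus $a$ is central, and the image of $K$ has order at most $2$.
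\end{proof}

\subsubsection{Commutators are central}
\begin{lem}\label{lem:Finger}
Let $U\subset F$ be a small disc around $\alpha_i$, and take the base point on its boundary loop $u$. Let $\gamma$ be any path from the base point to a point of $P\setminus U$, which avoids the interior of $U$ and meets $P$ only at its end. Then the meridian $m_\gamma$ defined by $\gamma$ satisfies $m_\gamma um_\gamma^{-1}=u^{-1}$ in $\bar K$.
\end{lem}

The change of base point is harmless, since the relations of $\bar K$ are defined by free homotopy classes.

\begin{proof}
We may assume that $\gamma$ is a generic immersion, and we use induction on its number of double points. If there are none, $um_\gamma$ is a $3$-loop for suitable orientations. The claim then follows from $(um_\gamma)^2=m_\gamma^2=1$.

Otherwise consider the last passage of $\gamma$ through a double point $q$. The final segment of $\gamma$, from $q$ to its end, has no other crossing. Let $\gamma''$ follow $\gamma$ up to its first passage through $q$, and then follow the final segment. Let $\gamma'$ be obtained from $\gamma$ by pushing the first strand through $q$ along the final segment and over its end. Both paths have fewer double points than $\gamma$, and $m_\gamma$ is the conjugate of $m_{\gamma'}$ by $m_{\gamma''}^{\pm1}$. Thus $m_\gamma$ is a product of three elements which invert $u$.
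\end{proof}

From now on we compute in $\bar K$. For $i<j<l$ the element $a_ia_ja_l$ is a $3$-loop. It follows that every $a_l$ inverts every $a_ia_j$. So the $u_i$ commute, they satisfy $u_i^3=1$, and
\begin{equation}\label{eq:Burau}
\sigma_i(u_i)=u_i,\qquad\sigma_i(u_{i+1})=u_{i+1}u_i,\qquad\sigma_i(u_{i-1})=u_{i-1}u_i^{-1}.
\end{equation}
In particular $\sigma:=\sigma_1\sigma_2\sigma_1$ sends $(u_1,u_2)$ to $(u_2^{-1},u_1)$.

Let $g,h\in\Pi_0$ and $j\ne i,i+1$. By Lemma \ref{lem:Finger}, both $\cj{h}{a_j}$ and $\cj{h}{(u_ia_ju_i^{-1})}$ invert $\cj{g}{u_i}$. Their product is $\cj{h}{u_i}^{\pm1}$. Therefore
\begin{equation}\label{eq:Commute}
\cj{h}{a_j}\ \text{ inverts }\ \cj{g}{u_i}\quad(j\neq i,i+1),\qquad\qquad \cj{h}{u_i}\ \text{ commutes with }\ \cj{g}{u_i}.
\end{equation}

\begin{prop}\label{prop:Nilpotent}
The elements $z_{g,h}=[\cj{g}{u_1},\cj{h}{u_2}]$, for $g,h\in\Pi_0$, are fixed by $B_8$ and central in $\bar K$. The group $Z$ which they generate is $[\bar E,\bar E]$. The quotient $\bar E/Z$ is a $k$-vector space on which the odd elements act by $-1$.
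\end{prop}

\begin{proof}
By \eqref{eq:Burau} and \eqref{eq:Commute}, each of $\sigma_1,\sigma_2,\sigma_3$ fixes one entry of the commutator $z_{g,h}$, and multiplies the other entry by an element commuting with the first. The remaining $\sigma_i$ fix both entries. So $B_8$ fixes $z_{g,h}$.

Applying $\sigma^2$ gives $z_{g,h}=[\cj{g}{u_1}^{-1},\cj{h}{u_2}^{-1}]$. By \eqref{eq:Commute}, this says that $z_{g,h}$ commutes with $\cj{f}{a_8}$ for every $f\in\Pi_0$. Applying $B_8$ again, it commutes with every $\cj{f}{a_j}$. Hence it is central.

Modulo $Z$, the element $\cj{g}{u_1}$ commutes with $\cj{h}{u_1}$ and $\cj{h}{u_2}$, and is inverted by $\cj{h}{a_j}$ for $j\geq3$. As $a_2=u_2a_3$ and $a_1=u_1a_2$, it is inverted by all the generators of $\bar K$, and so by all odd elements. Applying $\sigma$, the same holds for $\cj{g}{u_2}$.

Since $\Pi=K\Pi_0$, it follows that $Z$ contains the commutator of any $\Pi$-conjugate of $u_1$ with any $\Pi$-conjugate of $u_2$. So $Z$ is the group generated by all these commutators. This description shows that $Z$ is stable under $\Pi$ and under the slides, hence under $\Br$ by Lemma \ref{lem:Moves}(1).

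By Lemma \ref{lem:Moves}(2), every $2$-loop is now inverted modulo $Z$ by all odd elements, and so is central in $\bar E/Z$. The $2$-loops generate $\bar E$ and their cubes are trivial. This proves the remaining assertions.
\end{proof}

\subsubsection{The commutator pairing}
By Shapiro's lemma $M_0=H_1(K;k_\chi)$. This is the largest quotient of $H_1(K^+;k)$ on which the odd elements act by $-1$, the quotient map being $g\mapsto[g]$. So Proposition \ref{prop:Nilpotent} gives a surjection $M_0\to\bar E/Z$, and the commutator induces an alternating $k$-bilinear map
$$\omega:M_0\times M_0\to Z .$$
Both are $\Br_\chi$-equivariant. We write $Z$ additively, and we define
$$\zeta:k[\pi]\to Z,\qquad \zeta(r)=\omega(r[u_1],[u_2]).$$

\begin{lem}\label{lem:Zeta}
The map $\zeta$ is surjective, $\zeta(1)=0$, and $\zeta(r^*)=\zeta(r)$.
\end{lem}

\begin{proof}
Up to sign, the $z_{g,h}$ are the elements $\omega(g[u_1],h[u_2])$ with $g,h\in\pi$. As they are fixed by $B_8$, we have $\omega(g[u_1],h[u_2])=\omega(g[u_4],h[u_5])$. Apply the braid $\beta_f$ of Lemma \ref{lem:Moves}(3). It fixes the right-hand side, and it multiplies $[u_1]$ and $[u_2]$ by $\pm f$, with the same sign. Hence
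$$\omega(gf[u_1],hf[u_2])=\omega(g[u_1],h[u_2])=\zeta(gh^{-1}),$$
and $\zeta$ is surjective. We have $\zeta(1)=0$ because $u_1$ and $u_2$ commute. Finally, applying $\sigma$,
$$\zeta(g)=\omega(-g[u_2],[u_1])=\omega([u_1],g[u_2])=\zeta(g^{-1}).\qedhere$$
\end{proof}

\subsection{The homomorphism is injective on $E$}

\subsubsection{The ideal $I$ acts trivially}
\begin{prop}\label{prop:Ideal}
The surjection $M_0\to E/[E,E]$ vanishes on $IM_0$.
\end{prop}

\begin{proof}
Let $M_1\subset M_0$ be the sum of the $(\beta-1)M_0$, where $\beta$ runs over the elements of $\Br_\chi$ which are trivial in $\Gamma$. It is a $k[\pi]$-submodule, it is stable under $\Br_\chi$, and it maps to zero in $E/[E,E]$. Put
$$J=\{r\in k[\pi]\mid r[u_1]\in M_1\}.$$
This is a left ideal, and it is a right ideal by Lemma \ref{lem:Moves}(3). By Lemma \ref{lem:Moves}(2), the class of a $2$-loop has the form $\pm g\,\beta[u_1]$ with $g\in\pi$ and $\beta\in\Br_\chi$. So $J$ does not change if $u_1$ is replaced by any other $2$-loop. These classes span $M_0$ by Lemma \ref{lem:Moves}(4), whence $JM_0\subset M_1$. It remains to show that $J$ contains the generators in \eqref{eq:Ideal}.

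Fix $j$, and take an annulus and a triple $(d_j,\eta,d)$ as in Lemma \ref{lem:AnnulusRelations}. We can arrange that the component of the complement of the annulus containing $x_0$ also contains a point $q\in P$, and is adjacent to $c'$. Both values of $\eta$ occur, since we can move one of the five remaining points across the annulus.

Join $x_0$ to $c'$ by a simple path outside the annulus. Let $c\in\Pi$ be the resulting loop, and let $\tau=\theta_0(c)$. Thus $\tau$ is $\eta$ times a conjugate of $c_j^{\pm1}$. Let $\beta$ be the braid of Lemma \ref{lem:AnnulusRelations} or its inverse, chosen so that it conjugates by $c^d$ the loops in the annulus based along our path. It fixes the loops which avoid the annulus. Applying $\beta-1$ to a $2$-loop in the annulus gives
\begin{equation}\label{eq:Power}
\tau^d-1\in J .
\end{equation}
If $d_j=1$, we get $c_j^3-1\in J$ and $c_j^2-1\in J$. Hence $c_j-1\in J$.

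Now let $d_j=4$ and $\eta=\varepsilon_j$. Write $c=a\ell$, where $a$ is a meridian, based along our path, of a point $p$ of the annulus, and $\ell$ is a simple loop parallel to $c$ which passes on the other side of $p$. Let $b$ be a meridian of $q$ avoiding the annulus, chosen so that $b,a,\ell$ are consecutive simple loops meeting only at $x_0$. Then $[a]-[b]\in M_0$, and by \eqref{eq:Conj} the module $M_1$ contains
$$(\beta-1)([a]-[b])=(\tau^4-1)[a]+2[c^4]=N(\tau)\big((\tau+1)[a]-2[\ell]\big).$$
Here we used $[c^4]=N(\tau)[c]$ and $[c]=[a]-[\ell]$.

There is a half twist exchanging $p$ and $q$ which sends $a$ to $b$ and fixes $\ell$. It belongs to $\Br_\chi$. Applying it to the last element and subtracting, we get
$$N(\tau)(\tau+1)\big([b]-[a]\big)\in M_1 .$$
As $[b]-[a]$ is the class of a $2$-loop, $N(\tau)(\tau+1)\in J$. By \eqref{eq:Power} also $N(\tau)(\tau-1)\in J$. Therefore $N(\tau)\in J$, and so $N(\varepsilon_jc_j)\in J$.
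\end{proof}

\subsubsection{Identification with the Heisenberg group}
Put $a=a_1$. Since $a^2=1$ in $\Gamma$, the element $\rho(a)$ has a unique lift $s\in Q$ with $s^2=1$. It acts by $1$ on $R[\delta]$ and on $\hat L_\theta/\ker\partial=R$. By Lemma \ref{lem:Push}, it acts by $-1$ on $\ker\partial/R[\delta]=M$. Its eigenspaces therefore give a decomposition
$$\hat L_\theta=M\oplus R\xi\oplus R[\delta],\qquad s\xi=\xi,\quad\partial\xi=1 .$$
Write $(A,v,\lambda,r)$ for the element of $Q$ given by
$$m\mapsto Am+\lambda(m)[\delta]\quad(m\in M),\qquad \xi\mapsto\xi+v+r[\delta].$$
Then $s=(-1,0,0,0)$, $z=(1,0,0,1)$, and
\begin{equation}\label{eq:Law}
(A,v,\lambda,r)(A',v',\lambda',r')=\big(AA',\ v+Av',\ \lambda A'+\lambda',\ r+r'+\lambda(v')\big).
\end{equation}
In $Q/\langle z\rangle$ the last coordinate lies in $R/k$. By Lemma \ref{lem:Push}, for $g\in K^+$ we have
\begin{equation}\label{eq:RhoE}
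\rho(g)=(1,v,\langle\,\cdot\,,v\rangle,r)\qquad\text{with } v=-[g]\text{ and some } r.
\end{equation}

The circles around $\alpha_1$ and $\alpha_2$ cross twice, with opposite signs, and the bigon between them contains one point of $P$. The two crossings thus contribute equally to the twisted intersection number, and
\begin{equation}\label{eq:Unit}
\langle[u_1],[u_2]\rangle=\pm2=\mp1 .
\end{equation}

\begin{prop}\label{prop:Heisenberg}
The homomorphism $\rho$ maps $E$ isomorphically onto
$$\big\{(1,v,\langle\,\cdot\,,v\rangle,\tfrac12\langle v,v\rangle+r)\ \big|\ v\in M,\ r\in R^+/k\big\}\cong H(M).$$
\end{prop}

\begin{proof}
By Proposition \ref{prop:Ideal} there is a surjection $M\to E/[E,E]$. By \eqref{eq:RhoE}, its composition with the second coordinate of $\rho$ is $-\mathrm{id}_M$. So $E/[E,E]\cong M$, and $E\cap\ker\rho\subset[E,E]$.

By Lemma \ref{lem:Zeta}, every element of $[E,E]$ is the image of some $\zeta(r)$. This image is trivial if $r\in k$ or $r^*=-r$. It is also trivial if $r\in I$, by Proposition \ref{prop:Ideal}. On the other hand, by \eqref{eq:Law} the commutator of two elements of the form \eqref{eq:RhoE} is $(1,0,0,\langle v',v\rangle-\langle v,v'\rangle)$. With \eqref{eq:Unit} this gives
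$$\rho(\zeta(r))=\big(1,0,0,\pm(r+r^*)\big).$$
If this element is trivial, then $r+r^*\in k+I$. Writing $2r=(r+r^*)+(r-r^*)$, we see that $\zeta(r)$ is trivial in $E$. Hence $\rho$ is injective on $E$, and it maps $[E,E]$ onto $R^+/k$.

For $x\in E$, the element $xax^{-1}a$ is inverted by $a$, and its class in $M$ is twice that of $x$. So every $v\in M$ comes from an element of $\rho(E)$ inverted by $s$. By \eqref{eq:Law}, the last coordinate of this element is $\frac12\langle v,v\rangle$. This determines $\rho(E)$. In the coordinates $(v,r)$, formula \eqref{eq:Law} becomes the law of $H(M)$.
\end{proof}

\subsection{The extension splits}
\begin{proof}[Proof of Theorem \ref{thm:First}]
Let $C'$ be the centralizer of $a$ in $\Gamma$. For $\gamma\in\Gamma$, the product of the involutions $a$ and $\gamma a\gamma^{-1}$ lies in $E$, so it has odd order. The two involutions are then conjugate by a power of their product. Hence $\Gamma=EC'$. By Proposition \ref{prop:Heisenberg}, $E\cap C'=R^+/k$.

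If $\gamma\in C'$, a lift of $\rho(\gamma)$ to $Q$ commutes with $s$, by the uniqueness of $s$. Thus $\rho(\gamma)=(A_\gamma,0,0,r_\gamma)$, and $\gamma\mapsto r_\gamma$ is a homomorphism
$$C'\to R/k=(R^+/k)\oplus R^-$$
which restricts to the identity on $E\cap C'$. Let $C$ be the preimage of $R^-$. Then $C'=(E\cap C')\,C$ and $E\cap C=1$, so $\Gamma=E\rtimes C$.

Conjugation by $\rho(\gamma)$ sends $(1,v,\lambda,r)$ to $(1,A_\gamma v,\lambda A_\gamma^{-1},r)$. As it preserves $\rho(E)$, the $R$-linear map $A_\gamma$ is an isometry. Since $\rho$ is injective on $E$, the element $\gamma$ acts on $E=H(M)$ by $(v,r)\mapsto(A_\gamma v,r)$. The form takes the value $1$ by \eqref{eq:Unit}.
\end{proof}

\section{Applications}\label{sec:Appl}

\subsection{A surjective endomorphism}
\begin{proof}[Proof of Corollary \ref{cor:Criterion}]
As $yy^*=1$, the formula
$$(v,r)\mapsto(yv,\ yry^*)$$
is well defined on $M\times(R^+/k)$. It is an endomorphism of $H(M)$ which commutes with the action of $C$. So it extends to $H(M)\rtimes C$ by the identity on $C$. It is surjective, because $(v,r)$ is the image of $(y^*v,y^*ry)$ for every $v\in M$ and $r\in R^+$.

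Choose $u,u'\in M$ with $\langle u,u'\rangle=1$, and put $v=(1-y^*y)u$. Then $yv=0$, while $\langle v,u'\rangle=1-y^*y\ne0$. So $(v,0)$ is a nontrivial element of the kernel.
\end{proof}

\subsection{A cyclic cover of a ball quotient}

\subsubsection{A forest of mirrors}
Let $\Lambda_0$ be the unitary group of $|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2$ over the ring of integers of $\mathbb Q(\sqrt2,i)$. The Galois conjugate form is definite, so $\Lambda_0$ acts properly and cocompactly on the complex ball $\mathbb B$ of dimension $2$, see \cite{Bor}. It contains the commuting reflections $r_1,r_2$ which change the signs of $z_1,z_2$. Their mirrors $H_1,H_2$ cross at the origin.

The curvature of $\mathbb B$ is bounded above by a negative constant. So there is $l>0$ such that a broken geodesic with right angles and sides longer than $l$ is a quasi-geodesic, and in particular cannot be a closed polygon. By residual finiteness, choose a normal subgroup $\Lambda_1\subset\Lambda_0$ of finite index whose nontrivial elements move every point by more than $2l$. Let $\mathcal H_i$ be the $\Lambda_1$-orbit of $H_i$.

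\begin{lem}\label{lem:Forest}
Distinct mirrors of the same family $\mathcal H_i$ are disjoint, and mirrors of different families are disjoint or orthogonal. The graph $\mathcal F$ whose vertices are the mirrors and whose edges are the crossing points is a forest.
\end{lem}

\begin{proof}
The reflection in a mirror of $\mathcal H_i$ is congruent to $r_i$ modulo $\Lambda_1$, and the stabilizer in $\Lambda_0$ of a point injects into $\Lambda_0/\Lambda_1$. So if two mirrors meet, their reflections are equal when they are in the same family, and are distinct and commute otherwise.

At a crossing point $q$, the product of the two reflections is the symmetry at $q$, and it is congruent to $r_1r_2$. For two crossing points $q\neq q'$, the product of the symmetries lies in $\Lambda_1$ and moves $q$ by $2\,d(q,q')$. Hence $d(q,q')>l$. A cycle of $\mathcal F$ would give a closed polygon excluded by the choice of $l$.
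\end{proof}

The image of $H_i$ in $\Lambda_1\backslash\mathbb B$ is a component of the fixed locus of $r_i$, so it is compact. Thus $H_i$ contains infinitely many crossing points. Choose a normal subgroup $\Lambda_2\subset\Lambda_1$ of finite index such that each of $H_1,H_2$ contains two crossing points which are not equivalent under $\Lambda_2$.

On the smooth projective surface $S=\Lambda_2\backslash\mathbb B$, the families $\mathcal H_1,\mathcal H_2$ give two smooth curves $D_1,D_2$, possibly disconnected, which meet transversally. Their dual graph $\Lambda_2\backslash\mathcal F$ is finite and all its vertices have valence at least $2$. So it contains a cycle. Orient the edges of this cycle coherently and the other edges arbitrarily, and lift the orientation to $\mathcal F$.

\subsubsection{The surface $X$ and the signs}
Choose general very ample curves $A_0,A_1\subset S$ such that $A_0\cdot A_1\geq2$ and the normal crossing divisor $D=D_1+D_2+A_0+A_1$ is divisible by $4$ in $\mathrm{Pic}(S)$. Let $X\to S$ be a cyclic cover of degree $4$ branched along $D$. Its singular points lie over the nodes of $D$, with local equation $w^4=x_1x_2$. They are of type $A_3$.

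Let $\hat G$ be the quotient of $\pi_1(S\setminus D)$ by the fourth powers of the meridians, which we now orient positively. Then $G=\pi_1(X_\reg)$ is the kernel of a homomorphism $\hat G\to\mathbb Z/4$ sending all meridians to $1$. At a node $p$ with local meridians $\mu,\mu'$ we can take $\nu_p=\mu\mu'^{-1}$.

\begin{lem}\label{lem:Central}
The meridians $b_0,b_1$ of $A_0,A_1$ are central in $\pi_1(S\setminus D)$.
\end{lem}

\begin{proof}
We use a theorem of Nori \cite[Proposition 3.27]{Nor}. Let $A$ and $D'$ be transverse curves on a smooth projective surface $S$. If $A$ is nodal, and the self-intersection of each of its components exceeds twice the number of nodes of that component, then the kernel of $\pi_1(S\setminus(A\cup D'))\to\pi_1(S\setminus D')$ is abelian.

Take $A=A_0\cup A_1$ and $D'=D_1\cup D_2$. Then $b_i$ commutes with this kernel. It also commutes with the fundamental group of the normal circle bundle of $A_i$, taken away from the nodes of $D$. The latter group maps onto $\pi_1(S\setminus D')$ by the Lefschetz theorem \cite{HL}.
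\end{proof}

In particular $\hat G=G\times\langle b_0\rangle$. We give the sign $+1$ to one point of $A_0\cap A_1$ and the sign $-1$ to the others. The remaining signs are as follows, where an arrow stands for a point of $D_1\cap D_2$ with the indicated orientation.
$$\begin{array}{c|cccccc}
p& D_1\cap A_0& D_1\cap A_1& D_2\cap A_0& D_2\cap A_1& D_1\to D_2& D_2\to D_1\\ \hline
\varepsilon_p&-1&-1&+1&-1&-1&+1
\end{array}$$
Let $R=R(X,\varepsilon)$. The signs are to be read through the following remark: if $x\in\mathbb F_9$ satisfies $x^4=1$, then $N(x)=1$ for $x=1$, and $N(x)=0$ otherwise. So the relation at $p$ says that $\nu_p$ does not have the eigenvalue $\varepsilon_p$.

\subsection{Second Main Theorem}

\subsubsection{An increasing chain of idempotents}
For a meridian $\mu$ of $D_1$ put $e(\mu)=N(\mu b_0^{-1})$, and for a meridian $\mu$ of $D_2$ put $e(\mu)=N(\mu b_1^{-1})$. These are idempotents of $R$ fixed by $*$. For idempotents we write $e\leq e'$ if $e=ee'=e'e$. This relation is transitive.

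\begin{lem}\label{lem:Monotone}
Let $\mu,\mu'$ be the local meridians at a point of $D_1\cap D_2$, oriented from the component of $\mu$ to that of $\mu'$. Then $e(\mu)\leq e(\mu')$.
\end{lem}

\begin{proof}
The central element $\iota=b_1b_0^{-1}$ satisfies $N(\iota)=N(-\iota)=0$, so $\iota^2=-1$. Call the two meridians $\mu_{(1)},\mu_{(2)}$, according to the curve $D_1$ or $D_2$ which they surround, and put $x_n=\mu_{(n)}b_0^{-1}$. The elements $\iota,x_1,x_2$ commute and have order dividing $4$. They generate a product of copies of $\mathbb F_9$, and it suffices to check the claim in each factor.

Every component of $D_1$ and $D_2$ meets both $A_0$ and $A_1$. The relations at these points give $x_1\neq-1,-\iota$ and $x_2\neq1,-\iota$. Thus
$$x_1\in\{1,\iota\},\qquad x_2\in\{\iota,-1\}.$$
In both sets, the idempotent $e(\mu_{(n)})$ equals $1$ at the first value and $0$ at the second. At a point $D_1\to D_2$ the relation excludes $(x_1,x_2)=(1,-1)$. At a point $D_2\to D_1$ it excludes $(x_1,x_2)=(\iota,\iota)$. In both cases it excludes $(e(\mu),e(\mu'))=(1,0)$.
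\end{proof}

All meridians of a component are conjugate. Going once around the oriented cycle, we thus obtain meridians $\mu_0,\ldots,\mu_m\in\pi_1(S\setminus D)$, with $m\ge2$, such that each pair $\mu_n,\mu_{n+1}$ is as in Lemma \ref{lem:Monotone} and $\mu_m$ is conjugate to $\mu_0$. As $\hat G=G\times\langle b_0\rangle$, we have $\mu_m=t\mu_0t^{-1}$ in $\hat G$ for some $t\in G$. Putting $e=e(\mu_0)$ and $e'=e(\mu_m)$, we get
\begin{equation}\label{eq:Chain}
e\leq e'=tet^{-1}.
\end{equation}

\subsubsection{The chain is not constant}\label{ss:Module}
\begin{lem}\label{lem:Strict}
We have $e\neq e'$ in $R$. In particular $R\neq0$.
\end{lem}

\begin{proof}
Let $\tilde D\subset\mathbb B$ be the preimage of $D$. The $\mu_n$ lie in $\pi_1(\mathbb B\setminus\tilde D)$, where they are meridians of mirrors $H^0,\ldots,H^m$ forming an oriented path in $\mathcal F$. Let $\mathcal S$ consist of $H^m$ and of the mirrors which can be reached from it by an oriented path. No oriented edge leaves $\mathcal S$. Moreover $H^0\notin\mathcal S$, because $\mathcal F$ is a forest.

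Since $\mathbb B$ is contractible, $H_1(\mathbb B\setminus\tilde D;\mathbb Z)$ is free abelian on the meridians of the irreducible components of $\tilde D$. Fix $i\in\mathbb F_9$ with $i^2=-1$, and define a character $\psi$ by its values on these meridians:
$$\begin{array}{c|cccccc}
\text{component}&\text{over }A_0&\text{over }A_1&\mathcal H_1\cap\mathcal S&\mathcal H_1\setminus\mathcal S&\mathcal H_2\cap\mathcal S&\mathcal H_2\setminus\mathcal S\\ \hline
\psi&1&i&1&i&i&-1
\end{array}$$
It descends to $G_1=\ker(\hat G\to\Lambda_2)$. Let $V$ be the induced representation of $\hat G$. As a $G_1$-module, $V$ is a direct sum of lines. The character of each line is given by the same table, with $\mathcal S$ replaced by one of its $\Lambda_2$-translates.

The elements $\nu_p$ lie in $G_1$, so their eigenvalues on $V$ can be read from the table. Up to inversion, they are $i$ on $A_0\cap A_1$. They lie in $\{1,i\}$ on $D_1\cap A_0$, in $\{-i,1\}$ on $D_1\cap A_1$, in $\{i,-1\}$ on $D_2\cap A_0$, and in $\{1,i\}$ on $D_2\cap A_1$. None of them equals the corresponding $\varepsilon_p$. At a point of $D_1\cap D_2$, the eigenvalue $\varepsilon_p$ would require an oriented edge leaving a translate of $\mathcal S$, and there is none.

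Hence $V$ is an $R$-module. On the line with character $\psi$, the idempotent $e(\mu_n)$ acts by $1$ if $H^n\in\mathcal S$ and by $0$ otherwise. So $e$ acts on it by $0$ and $e'$ by $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Second}]
Put $y=e't+(1-e')\in R$. By \eqref{eq:Chain} we have $e't(1-e')=te(1-e')=0$. Therefore
$$yy^*=e'+(1-e')=1,\qquad y^*y=t^{-1}e't+(1-e')=1-(e'-e).$$
By Lemma \ref{lem:Strict}, $y^*y\neq1$. Theorem \ref{thm:First} and Corollary \ref{cor:Criterion} now give a smooth projective surface whose fundamental group $H(M)\rtimes C$ is not Hopfian.

The center of this group contains $R^+/k$. The elements $(y^*)^ny^n\in R^+$, for $n\geq0$, are pairwise distinct, because an equality between two of them would give a left inverse of $y$. So $R^+/k$ is an infinite-dimensional vector space over $k$.
\end{proof}

\begin{rem}
Finite local monodromy in Lemma \ref{lem:Finite} comes from working in positive characteristic, and so our groups have torsion. The construction does not decide whether torsion-free projective groups, or fundamental groups of complements of plane algebraic curves, are always Hopfian.
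\end{rem}

\end{document}
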